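\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\divi}{div}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\FF{\mathbb{F}}
\newcommand\PP{\mathbb{P}}
\newcommand\Aff{\mathbb{A}}
\newcommand\Ga{\mathbb{G}_a}
\newcommand\OO{\mathcal{O}}
\newcommand\Fpbar{\overline{\mathbb{F}}_p}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[Uniruledness in families]{Uniruledness in families in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

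\begin{document}

\begin{abstract}
We show that, in every characteristic $p>0$, uniruledness is not a closed, or even a constructible, condition in smooth projective families. Namely, we construct a smooth projective family of simply connected supersingular surfaces over a curve which has infinitely many unirational fibers, although its geometric generic fiber is not uniruled. These surfaces are given birationally by two explicit equations, and we determine exactly which of them are uniruled. Finally, in higher dimension and allowing singularities, we construct a projective family over a curve over $\Fpbar$ in which every closed fiber is unirational and the geometric generic fiber is not uniruled.
\end{abstract}

\maketitle

\section{Introduction}
Theorems of Fujiki and Levine show that uniruledness is invariant under smooth projective deformations in characteristic zero \cite{Fujiki, Levine}. In this paper we study the set of uniruled fibers of a family in positive characteristic, and prove that it need not be algebraic.

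\subsection{The uniruled locus}
Let $X$ be an $n$-dimensional irreducible variety over an algebraically closed field. One calls $X$ \emph{uniruled} if there is a dominant rational map $\PP^1\times Y\dashrightarrow X$ with $\dim Y=n-1$, and \emph{unirational} if there is a dominant rational map from a projective space to $X$. The \emph{uniruled locus} of a family $X\to B$ is the set of points of $B$ whose geometric fiber is uniruled.

For a smooth projective family in any characteristic, this locus is a countable union of closed subsets \cite[Theorem~IV.1.8]{Kollar}. In characteristic $p$ it need not be open, as Shioda's unirational Fermat surfaces show \cite{Shioda74}. The remaining issue is whether finitely many closed subsets suffice.

\begin{question}\label{q:closed}
Is the uniruled locus of a smooth projective family of varieties in characteristic $p>0$ closed?
\end{question}

For simply connected surfaces, a positive answer was suggested by a conjecture of Shioda \cite{Shioda77}. Call a smooth projective surface \emph{supersingular} if its Picard number $\rho$ equals its second Betti number $b_2$. Uniruled surfaces are supersingular, and Shioda conjectured that simply connected supersingular surfaces are unirational. If one grants the Tate conjecture, supersingularity over $\Fpbar$ means that the Newton polygon of $H^2$ is a straight line, and this is a closed condition. Church \cite{Church} recently disproved Shioda's conjecture by exhibiting simply connected supersingular surfaces which are not uniruled. This leaves open the possibility that some finer closed condition cuts out the uniruled surfaces, and we know of no earlier answer to Question \ref{q:closed} in any dimension. We answer it in the negative.

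\begin{theorem}[Uniruledness is not constructible]\label{thm:main}
For every prime $p$, there exist a smooth connected curve $B$ over $\Fpbar$ and a smooth projective morphism $X\to B$ with the following properties.
\begin{enumerate}
\item All geometric fibers are simply connected supersingular surfaces.
\item Infinitely many closed fibers are unirational.
\item The geometric generic fiber and infinitely many closed fibers are not uniruled. Each of these fibers contains only finitely many curves of geometric genus at most one.
\end{enumerate}
\end{theorem}

Consequently, Shioda's conjecture cannot be repaired by adding a hypothesis which is constructible in families, such as a condition on finitely many dimensions of coherent cohomology groups. The theorem also shows that unirationality and rational connectedness are not constructible conditions in characteristic $p$. It may be compared with the theorem of Hassett--Pirutka--Tschinkel \cite{HPT}, who found a smooth family of complex fourfolds with a dense set of rational fibers and with irrational very general fiber.

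\subsection{An explicit family of surfaces}
We deduce Theorem \ref{thm:main} from a complete description of the uniruled locus in a family with two parameters. Let $k$ be an algebraically closed field of characteristic $p$, and let $q\geq 16$ be a power of $p$. For $s,t\in k\setminus\FF_q$, the equations
\begin{equation}\label{eq:surface}
z_1^q-z_1=x^{p+1}-y^{p+1},\qquad z_2^q-z_2=sx^{p+1}-ty^{p+1}
\end{equation}
define a smooth irreducible surface $U_{s,t}\subset\Aff^4_k$.

\begin{theorem}[Uniruledness detects Frobenius orbits]\label{thm:criterion}
For $s,t\in k\setminus\FF_q$, the following four conditions are equivalent.
\begin{enumerate}
\item The surface $U_{s,t}$ is unirational.
\item The surface $U_{s,t}$ is uniruled.
\item The surface $U_{s,t}$ contains a curve of geometric genus at most one.
\item There is an $e\in\ZZ$ such that $t=s^{q^e}$.
\end{enumerate}
\end{theorem}

Thus the uniruled locus is the union of the graphs of all powers of the $q$-Frobenius, a Zariski dense union of curves in the $(s,t)$-plane.

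\subsection{Families whose closed fibers are all unirational}
Suppose that every closed fiber of a family of varieties over an algebraically closed field $k$ is uniruled. If $k$ is uncountable, or has characteristic zero, then the geometric generic fiber is uniruled as well; see \cite[\S IV.1]{Kollar}. Our last theorem shows that this fails over $\Fpbar$.

\begin{theorem}[Closed fibers do not detect uniruledness]\label{thm:all}
For every prime $p$, there exist a dense open subset $T\subset \Aff^1_{\Fpbar}$ and a flat projective morphism $Y\to T$ with geometrically integral fibers such that every closed fiber is unirational and the geometric generic fiber is not uniruled. In fact, the latter has a smooth dense affine open subset which contains no rational curve.
\end{theorem}

The fibers in Theorem \ref{thm:all} have large dimension, depending on $p$, and we do not resolve their singularities. We do not know whether such a family of surfaces exists.

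The closest result known to us is due to Bogomolov--Tschinkel \cite{BT}, who found Kummer surfaces over $\Fpbar$ which are not uniruled but have a rational curve through every closed point. A similar contrast between algebraic and transcendental values of a parameter occurs, for tight closure, in the work of Brenner--Monsky \cite{BM}.

\subsection{The method}
All of our varieties are Artin--Schreier covers of affine space. To produce rational curves, we fiber them by forms of the additive group and make an inseparable base change, in the spirit of Shioda's treatment of Fermat surfaces \cite{Shioda74}.

To exclude rational curves, we use that $z^q-z$ has $q$ times as many poles as $z$, while its differential is just $-dz$. We then count zeros of differentials as in the Mason--Stothers theorem \cite{Mason}. This requires separable functions, so we first remove powers of Frobenius from $x$ and $y$ independently. That device is used by Church for product-quotient surfaces \cite{Church}. In our situation it moves the point $(s,t)$, and this is the source of condition (4) in Theorem \ref{thm:criterion}. Artin--Schreier equations were used by Pheidas \cite{Pheidas} to recognize Frobenius orbits in a different context, that of Hilbert's tenth problem.

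Theorem \ref{thm:all} needs one more idea. Every $t\in\Fpbar$ satisfies $t=t^{q^e}$ for some $e>0$, whereas a transcendental $t$ does so only for $e=0$. We rule out the exponent $e=0$ by adding equations which come from a non-trivial translation of an elliptic curve. The graph of such a translation is disjoint from the diagonal, but meets the graph of every positive power of Frobenius.

\section{Artin--Schreier covers of affine space}
The following conventions are in force for the rest of the paper.

\begin{assumption}
The field $k$ is algebraically closed of characteristic $p>0$, and $q=p^f$ satisfies $q\geq16$. We write $\wp(z)=z^q-z$.
\end{assumption}

For a $k$-algebra $R$, the set $\wp(R)$ is an additive subgroup of $R$. For $g\in R$ and $e\geq0$ we have
\begin{equation}\label{eq:telescope}
g^{q^e}-g=\wp\big(g+g^q+\dots+g^{q^{e-1}}\big)\in\wp(R).
\end{equation}

\subsection{Irreducibility}
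Given $G_1,\dots,G_N\in k[X_1,\dots,X_M]$, we denote by
\[
W(G_1,\dots,G_N)\subset\Aff^{M+N}_k
\]
the closed subscheme defined by $\wp(z_j)=G_j$ for $1\leq j\leq N$. It is a torsor over $\Aff^M_k$ under the constant group $\FF_q^N$, acting by translation on the $z_j$. In particular, it is finite \'etale over $\Aff^M_k$, and hence smooth.

\begin{lemma}\label{lem:irreducible}
Suppose that, for every non-zero $\alpha\in\FF_q^N$, the polynomial $\sum_j\alpha_jG_j$ is non-zero and has degree prime to $p$. Then $W(G_1,\dots,G_N)$ is irreducible.
\end{lemma}

\begin{proof}
Otherwise, the stabilizer of a connected component is a proper subgroup of $\FF_q^N$. It is therefore killed by $a\mapsto\Tr_{\FF_q/\FF_p}(\sum_j\alpha_ja_j)$ for some $\alpha\neq0$. The function
\[
g=\sum_{j=1}^N\sum_{i=0}^{f-1}(\alpha_jz_j)^{p^i}
\]
is invariant under this stabilizer, so its restriction to the component is a polynomial in $X_1,\dots,X_M$. Since $g^p-g=\sum_j\alpha_jG_j$, the right-hand side is zero or has degree divisible by $p$. This contradicts the hypothesis.
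\end{proof}

Lemma \ref{lem:irreducible} applies to $U_{s,t}$, because $1$ and $s$ are linearly independent over $\FF_q$.

Our rational curves will come from the following standard fact, which is a special case of the splitting of connected unipotent groups over perfect fields \cite[Corollary~15.5]{Borel}.

\begin{lemma}\label{lem:Ga}
Over a perfect field, every smooth connected one-dimensional closed subgroup of $\Ga^N$ is isomorphic to $\Ga$.
\end{lemma}

\subsection{Two lemmas on function fields}
Let $C$ be a smooth projective connected curve over $k$, and let $K=k(C)$. For $g\in K$, we write $(g)_\infty$ for the divisor of poles of $g$ and $\deg g$ for the degree of that divisor. We have $dg=0$ if and only if $g\in K^p$. For all $z\in K$,
\begin{equation}\label{eq:poles}
(\wp(z))_\infty=q\,(z)_\infty\qquad\text{and}\qquad d\wp(z)=-dz.
\end{equation}

\begin{lemma}\label{lem:root}
If $g\in K$ and $g^p\in\wp(K)$, then $g\in\wp(K)$.
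\end{lemma}

\begin{proof}
Write $g^p=z^q-z$. Then $z=z^q-g^p$ is a $p$-th power, say $z=h^p$. Hence $g^p=\wp(h)^p$, and $g=\wp(h)$.
\end{proof}

\begin{lemma}\label{lem:mason}
Assume that $C$ has genus at most one. Let $x,h\in K$, and put $v=x^{p+1}$. If $dx\neq0$ and $dv=dh$, then $\deg v\leq3\deg h$.
\end{lemma}

\begin{proof}
The differential $dv=x^p\,dx$ is non-zero. At a zero of $x$ of order $a$, it vanishes to order at least $pa$. It therefore has at least $p\deg x\geq\frac23\deg v$ zeros, counted with multiplicity. As it equals $dh$, it has at most $2\deg h$ poles. On a curve of genus at most one, a non-zero differential has no more zeros than poles. Thus $\frac23\deg v\leq2\deg h$.
\end{proof}

\section{Uniruledness and Frobenius orbits}
This section contains the proofs of Theorems \ref{thm:criterion} and \ref{thm:main}.

\subsection{Curves of genus at most one}
For a non-constant function $x$ on a curve $C$, let $\deg_i x$ be its inseparable degree. This is the largest power $r$ of $p$ such that $x\in k(C)^r$. The next proposition shows that a curve of low genus on $U_{s,t}$ determines an exponent $e$ with $t=s^{q^e}$. We will need the formula for $e$ in Section \ref{sec:all}.

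\begin{proposition}\label{prop:lowgenus}
Let $K$ be the function field of a curve of genus at most one over $k$. Let $s,t\in k$, and let $x,y\in K$ be not both constant. Suppose that
\[
x^{p+1}-y^{p+1}\in\wp(K)\qquad\text{and}\qquad sx^{p+1}-ty^{p+1}\in\wp(K).
\]
Then $x$ and $y$ are both non-constant, and there is an $e\in\ZZ$ such that
\[
\deg_i y=q^e\deg_i x\qquad\text{and}\qquad t=s^{q^e}.
\]
\end{proposition}

\begin{proof}
Consider the following three operations.
\begin{enumerate}
\item[(a)] Interchange $(x,s)$ and $(y,t)$.
\item[(b)] If $x,y\in K^p$, replace $x,y,s,t$ by their $p$-th roots.
\item[(c)] If $y$ is non-constant and lies in $K^q$, replace $y,t$ by their $q$-th roots.
\end{enumerate}
Each of them preserves the hypothesis. For (b) this is Lemma \ref{lem:root}, and for (c) it is \eqref{eq:telescope}. Moreover, the conclusion holds before an operation if and only if it holds after it, with $e$ replaced by $-e$, $e$ and $e-1$, respectively. Using (a) and (b), we reduce to the case $dx\neq0$. Using (c), we can further arrange that $y$ is constant or that $\deg_i y<q$. It now suffices to prove that $dy\neq0$ and $s=t$.

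Put $v=x^{p+1}$ and $w=y^{p+1}$, and choose $z_1,z_2\in K$ with
\[
\wp(z_1)=v-w,\qquad\wp(z_2)=sv-tw.
\]
By \eqref{eq:poles}, we have
\begin{equation}\label{eq:zpoles}
q\,(z_j)_\infty\leq(v)_\infty+(w)_\infty\qquad(j=1,2).
\end{equation}

Suppose first that $dy=0$. Then $dv=-dz_1$. Hence $z_1$ is non-constant, and Lemma \ref{lem:mason} gives $\deg v\leq3\deg z_1$. Together with \eqref{eq:zpoles}, this yields
\begin{equation}\label{eq:lower}
(q-3)\deg z_1\leq\deg w.
\end{equation}
In particular $y$ is non-constant. Write $y=y_1^r$, where $r=\deg_i y$, so that $1<r<q$ and $dy_1\neq0$. Define
\[
h=z_1^{q/r}+y_1^{p+1}.
\]
Then $h^r=z_1^q+w=z_1+v$. Since $p$ divides $q/r$, we also have $dh=d(y_1^{p+1})$. A second application of Lemma \ref{lem:mason} gives
\[
\deg w=r\deg(y_1^{p+1})\leq3r\deg h=3\deg(z_1+v)\leq12\deg z_1.
\]
As $q\geq16$, this contradicts \eqref{eq:lower}. We conclude that $dy\neq0$.

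Suppose now that $s\neq t$. From $dz_1=dw-dv$ and $dz_2=t\,dw-s\,dv$ we obtain
\[
dv=d\Big(\frac{tz_1-z_2}{s-t}\Big),\qquad dw=d\Big(\frac{sz_1-z_2}{s-t}\Big).
\]
By \eqref{eq:zpoles}, each of the two functions in parentheses has degree at most $(\deg v+\deg w)/q$. Applying Lemma \ref{lem:mason} to $v$ and to $w$ and adding, we find
\[
\deg v+\deg w\leq\frac6q\,(\deg v+\deg w).
\]
This is impossible. Hence $s=t$.
\end{proof}

\subsection{Unirationality along the graphs of Frobenius}
We now establish the converse, in a form which will also give simple connectedness.

\begin{proposition}\label{prop:unirational}
Let $s,t\in k\setminus\FF_q$, and suppose that $t=s^{q^e}$ for some $e\in\ZZ$. Then the function field of $U_{s,t}$ has a finite purely inseparable extension which is purely transcendental over $k$.
\end{proposition}

\begin{proof}
Since $U_{s,t}\cong U_{t,s}$, we can assume that $e\geq0$. Let $U'$ be the pull-back of $U_{s,t}\to\Aff^2_k$ along the finite purely inseparable morphism
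\[
\Aff^2_k\to\Aff^2_k,\qquad(x,c)\mapsto(x,y)=\big(x,(x+c)^{q^e}\big).
\]
Then $U'$ is smooth and homeomorphic to $U_{s,t}$. It is therefore integral, and $k(U')$ is a finite purely inseparable extension of $k(U_{s,t})$.

By \eqref{eq:telescope} and the equality $t=s^{q^e}$, we have
\[
y^{p+1}\equiv(x+c)^{p+1},\qquad ty^{p+1}\equiv s(x+c)^{p+1}\pmod{\wp(k[x,c])}.
\]
Choose $\zeta\in k$ with $\zeta^p+\zeta+1=0$, and put $u=x-\zeta c$. Then
\[
(x+c)^{p+1}-x^{p+1}=cx^p+c^px+c^{p+1}=cu^p+c^pu.
\]
After translating $z_1$ and $z_2$ by polynomials in $x$ and $c$, the equations of $U'$ thus become
\[
\wp(z_1)=-(cu^p+c^pu),\qquad\wp(z_2)=-s(cu^p+c^pu).
\]
These equations are additive in $(u,z_1,z_2)$. So the generic fiber of $c\colon U'\to\Aff^1_k$ is a closed subgroup of $\Ga^3$ over $k(c)$. This subgroup is smooth of dimension one, being \'etale over the $u$-line. It is connected because $U'$ is irreducible, and a connected group scheme over a field is geometrically connected. By Lemma \ref{lem:Ga}, it becomes isomorphic to $\Ga$ over the perfect closure of $k(c)$, and hence over $k(c^{1/p^a})$ for some $a$. It follows that $k(U')(c^{1/p^a})$ is a rational function field in one variable over $k(c^{1/p^a})$.
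\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
The implications $(1)\Rightarrow(2)\Rightarrow(3)$ follow from the definitions, and $(4)\Rightarrow(1)$ follows from Proposition \ref{prop:unirational}. Since $U_{s,t}$ is finite over the $(x,y)$-plane, the functions $x$ and $y$ are not both constant on any curve in $U_{s,t}$. Thus $(3)\Rightarrow(4)$ follows from Proposition \ref{prop:lowgenus}.
\end{proof}

\subsection{Smooth projective models}
The curves which appear in the next lemma belong to a class of supersingular curves studied by van der Geer and van der Vlugt \cite{GV}.

\begin{lemma}\label{lem:supersingular}
For $s,t\in k\setminus\FF_q$, every smooth projective surface birational to $U_{s,t}$ is supersingular.
\end{lemma}

\begin{proof}
Let $C_s$ be the smooth projective model of the curve $W(x^{p+1},sx^{p+1})$, which is irreducible by Lemma \ref{lem:irreducible}. It is a Galois cover of $\PP^1$ with group $\FF_q^2$. Its first $\ell$-adic cohomology group is spanned by the cohomology of its quotients by subgroups of index $p$. Each such quotient has an equation $g^p-g=\gamma x^{p+1}$ with $\gamma\in k^\times$. After rescaling $g$ and $x$, this is the Hermitian curve $g^p+g=x^{p+1}$, whose Jacobian is isogenous to a power of a supersingular elliptic curve. The same is therefore true of the Jacobians of $C_s$ and $C_t$, so that
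\[
\rho(C_s\times C_t)=2+4\,g(C_s)\,g(C_t)=b_2(C_s\times C_t).
\]
Subtracting the Artin--Schreier coordinates defines a dominant rational map $C_s\times C_t\dashrightarrow U_{s,t}$. For a dominant rational map of smooth projective surfaces, the number $b_2-\rho$ of the target is at most that of the source \cite{Shioda74}. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\sigma$ be an indeterminate. By resolution of singularities for surfaces \cite{Lipman}, the smooth surface $U_{\sigma,\sigma+1}$ over an algebraic closure of $\Fpbar(\sigma)$ has a smooth projective compactification. This compactification is defined over a finite extension of $\Fpbar(\sigma)$. Spreading out, we obtain a smooth connected curve $B$ over $\Fpbar$, a non-constant morphism $\sigma\colon B\to\Aff^1\setminus\FF_q$, and a smooth projective morphism $X\to B$ such that, for every geometric point $b$ of $B$, the fiber $X_b$ contains $U_{\sigma(b),\sigma(b)+1}$ as a dense open subset. The image of $\sigma$ omits only finitely many points of $\Aff^1$.

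For each $e\geq1$, the equation $s^{q^e}=s+1$ has $q^e$ distinct solutions in $\Fpbar$. By Theorem \ref{thm:criterion}, infinitely many closed fibers are therefore unirational. This proves (2).

If $s$ is transcendental over $\FF_p$, then $s^{q^e}\neq s+1$ for all $e\in\ZZ$. The same holds if $s$ is algebraic of degree prime to $p$ over $\FF_q$, because an $\FF_q$-automorphism of $\FF_q(s)$ which sends $s$ to $s+1$ has order $p$. If $\sigma(b)$ is of one of these two kinds, Theorem \ref{thm:criterion} shows that $X_b$ is not uniruled. It also shows that every curve of geometric genus at most one on $X_b$ is among the finitely many components of $X_b\setminus U_{\sigma(b),\sigma(b)+1}$. This proves (3).

By Lemma \ref{lem:supersingular}, it only remains to show that the geometric fibers are simply connected. First let $X_b$ be a unirational closed fiber. Theorem \ref{thm:criterion} and Proposition \ref{prop:unirational} provide a purely inseparable dominant rational map $\PP^2\dashrightarrow X_b$, which is defined outside a finite set. A connected finite \'etale cover of $X_b$ pulls back to a connected finite \'etale cover of the complement of this finite set. By purity of the branch locus, its degree is one. So $X_b$ is simply connected.

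Next, take a connected finite \'etale cover of the geometric generic fiber. It spreads out to a finite \'etale cover of $X\times_BB'$, with geometrically connected fibers over $B'$, for some curve $B'$ dominating $B$. By (2), some fiber of $X\times_BB'\to B'$ is unirational, so the cover has degree one. Thus the geometric generic fiber is simply connected. Its fundamental group surjects onto that of every geometric fiber \cite[Expos\'e~X, Corollaire~2.4]{SGA1}, which proves (1).
\end{proof}

\section{A family whose closed fibers are all unirational}\label{sec:all}
We turn to Theorem \ref{thm:all}. For a vector $x=(x_1,\dots,x_n)$ and a power $r$ of $p$, we write $x^{(r)}=(x_1^r,\dots,x_n^r)$.

\subsection{A criterion for unirationality}
Let $X=(X_1,\dots,X_M)$, and consider polynomials over $k$ of the form
\[
G_j(X)=A_j(X)+B_j(X,X)\qquad(1\leq j\leq N),
\]
where $A_j$ is an additive polynomial and $B_j$ is a polynomial which is additive in each of its two vector arguments.

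\begin{definition}
A homomorphism $P\colon\Ga\to\Ga^M$ over $k$ is \emph{isotropic} if $B_j(P(u),P(u))\in\wp(k[u])$ for all $j$.
\end{definition}

\begin{lemma}\label{lem:isotropic}
Suppose that $W=W(G_1,\dots,G_N)$ is irreducible, and that there are isotropic homomorphisms $P_1,\dots,P_\nu$ whose sum $\Ga^\nu\to\Ga^M$ is surjective. Then $W$ is unirational.
\end{lemma}

\begin{proof}
Let $L$ be a perfect field containing $k$, and let $(a,b)\in W(L)$, with $a\in L^M$ and $b\in L^N$. Let $P$ be isotropic, and write $B_j(P(u),P(u))=\wp(g_j(u))$. Substituting
\[
X=a+P(u),\qquad z_j=b_j+g_j(u)+h_j
\]
in the equations of $W$, we get
\[
\wp(h_j)=A_j(P(u))+B_j(a,P(u))+B_j(P(u),a)\qquad(1\leq j\leq N).
\]
These equations are additive in $(u,h_1,\dots,h_N)$. They define a closed subgroup of $\Ga^{1+N}$ over $L$ which is finite \'etale over the $u$-line. By Lemma \ref{lem:Ga}, its identity component is isomorphic to $\Ga$. Hence $W$ has a point over a rational function field $L(r)$ whose $X$-coordinate is $a+P(u)$, with $u\in L(r)$ transcendental over $L$.

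We start from the origin of $W$ and apply this construction to $P_1,\dots,P_\nu$ in turn, passing to the perfect closure after each step. The result is a point of $W$ over the perfect closure of a rational function field $k(r_1,\dots,r_\nu)$. Its $X$-coordinate is $\sum_iP_i(u_i)$, where $u_1,\dots,u_\nu$ are algebraically independent over $k$. This point lies over the generic point of $\Aff^M_k$, and hence over the generic point of $W$. As $k(W)$ is finitely generated, it embeds in $k(r_1^{1/p^m},\dots,r_\nu^{1/p^m})$ for some $m$. The latter field is purely transcendental over $k$.
\end{proof}

\subsection{Construction of the family}
Fix an elliptic curve $E$ over $\FF_p$ with a non-zero point $\tau\in E(\FF_p)$. For a power $r$ of $p$, let $\varphi_r$ be the $r$-power Frobenius endomorphism of $E$. The two curves
\[
\Gamma_0=\{(\varphi_p(a),a):a\in E\},\qquad\Gamma_1=\{(\varphi_p(a)+\tau,a):a\in E\}
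\]
in $E\times E$ are disjoint and are defined over $\FF_p$.

\begin{lemma}\label{lem:forms}
There is an embedding $E\subset\PP^{n-1}$ over $\FF_p$, with image in no hyperplane, which has the following property. If $\mathcal B_i$ denotes the space of bilinear forms on $\FF_p^n$ which vanish on the curve $\Gamma_i\subset\PP^{n-1}\times\PP^{n-1}$, then $\mathcal B_0+\mathcal B_1$ is the space of all bilinear forms on $\FF_p^n$.
\end{lemma}

\begin{proof}
Embed $E$ in $\PP^2$, and let $\mathcal I_i$ be the ideal sheaf of $\Gamma_i$ in $\PP^2\times\PP^2$. Since $\Gamma_0$ and $\Gamma_1$ are disjoint, the map $\mathcal I_0\oplus\mathcal I_1\to\OO$ is surjective. By Serre vanishing, for $d$ large, every form of bidegree $(d,d)$ is the sum of a form vanishing on $\Gamma_0$ and a form vanishing on $\Gamma_1$. Under the $d$-th Veronese embedding of $\PP^2$, forms of bidegree $(d,d)$ are precisely the bilinear forms. Take $\PP^{n-1}$ to be the linear span of the image of $E$. Every bilinear form on a subspace extends to the whole space, so the required property holds.
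\end{proof}

Fix such an embedding. The integer $n$ does not depend on $q$, and from now on we also require that
\[
q>6n.
\]
Let $x=(x_1,\dots,x_n)$ and $y=(y_1,\dots,y_n)$. Let $\mathcal F\subset\FF_p[x,y]$ be the $\FF_p$-vector space spanned by the following polynomials:
\begin{align}
&x_i\ \text{ and }\ y_i&&(1\leq i\leq n),\label{eq:F1}\\
&D_{ij}=x_i^px_j-y_i^py_j&&(1\leq i,j\leq n),\label{eq:F2}\\
&\beta(x^{(p)},x)&&(\beta\in\mathcal B_0),\label{eq:F3}\\
&\beta(y^{(p)},x)&&(\beta\in\mathcal B_1).\label{eq:F4}
\end{align}
Choose a basis $F_1,\dots,F_N$ of $\mathcal F$. For $t\in k\setminus\FF_q$, define
\[
V_t=W(F_1,\dots,F_N,\ tD_{11},\dots,tD_{nn}).
\]
The $F_j$ are linearly independent over $\FF_q$, and so are the $D_{ii}$. Since $t\notin\FF_q$, the $N+n$ polynomials defining $V_t$ are then linearly independent over $\FF_q$. Each non-trivial $\FF_q$-linear combination of them has degree $1$ or $p+1$. By Lemma \ref{lem:irreducible}, the scheme $V_t$ is a smooth irreducible affine variety of dimension $2n$.

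\subsection{Algebraic parameters}

\begin{proposition}\label{prop:algebraic}
If $t\in k\setminus\FF_q$ is algebraic over $\FF_p$, then $V_t$ is unirational.
\end{proposition}

\begin{proof}
Each polynomial defining $V_t$ is the sum of a linear form and a form of degree $p+1$ which is the restriction to the diagonal of a bi-additive polynomial. So we can use Lemma \ref{lem:isotropic}.

Let $Q=q^e$, with $e\geq1$, satisfy $t^Q=t$. Let $\lambda\in k^n$ represent a point $a\in E(k)$ such that
\begin{equation}\label{eq:lang}
\varphi_Q(a)=a+\tau.
\end{equation}
We claim that the homomorphism
\[
P_{Q,\lambda}(u)=(\lambda u,\ \lambda^{(Q)}u^Q)
\]
is isotropic. The linear forms \eqref{eq:F1} impose no condition. With $g=\lambda_i^p\lambda_ju^{p+1}$, the polynomials $D_{ij}$ and $tD_{ij}$ restrict to $g-g^Q$ and $tg-(tg)^Q$, respectively. Both lie in $\wp(k[u])$ by \eqref{eq:telescope}. The forms \eqref{eq:F3} restrict to zero because $(\lambda^{(p)},\lambda)$ represents a point of $\Gamma_0$. Finally, $\lambda^{(pQ)}$ represents $\varphi_p(a+\tau)=\varphi_p(a)+\tau$. Thus $(\lambda^{(pQ)},\lambda)$ represents a point of $\Gamma_1$, and the forms \eqref{eq:F4} restrict to zero too. This proves the claim.

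The isogeny $\varphi_Q-1$ is separable of degree $\#E(\FF_Q)$, so \eqref{eq:lang} has $\#E(\FF_Q)$ solutions. For $Q$ large, this exceeds the degree of $E\subset\PP^{n-1}$. As $E$ lies in no hyperplane, the corresponding vectors $\lambda$ then span $k^n$. The images of the $P_{Q,\lambda}$ therefore sum to the subgroup
\[
H_Q=\{(x,x^{(Q)}):x\in k^n\}\subset k^n\times k^n.
\]
The same argument applies with $Q^2$ in place of $Q$. The group $H_Q+H_{Q^2}$ surjects onto the first factor. It also contains $(0,x^{(Q^2)}-x^{(Q)})$ for every $x\in k^n$, and these elements fill the second factor because $k$ is algebraically closed. Hence finitely many isotropic homomorphisms have a surjective sum, and Lemma \ref{lem:isotropic} applies.
\end{proof}

\subsection{Transcendental parameters}
Let $K=k(u)$, and denote the derivative with respect to $u$ by a prime. We first prove a statement which does not involve $t$.

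\begin{lemma}\label{lem:cramer}
Let $x,y\in K^n$, and suppose that $F(x,y)\in\wp(K)$ for all $F\in\mathcal F$. Then $x'=0$ or $y'=0$.
\end{lemma}

\begin{proof}
Suppose that $x'\neq0$ and $y'\neq0$. Let $\Delta$ be the least effective divisor on $\PP^1_k$ such that $(x_i)_\infty\leq\Delta$ and $(y_i)_\infty\leq\Delta$ for all $i$. Then $\deg\Delta>0$. Put
\[
\Theta=\frac{2(p+1)}{q}\,\Delta,
\]
a divisor with rational coefficients. For an effective such divisor $D$, let $\mathcal L(D)$ be the $k$-vector space of $g\in K$ with $(g)_\infty\leq D$.

Let $F\in\mathcal F$, and write $F(x,y)=\wp(z)$. By \eqref{eq:poles}, we have $q(z)_\infty\leq(p+1)\Delta$ and $F(x,y)'=-z'$. Since $(z')_\infty\leq2(z)_\infty$, it follows that
\begin{equation}\label{eq:small}
F(x,y)'\in\mathcal L(\Theta)\qquad\text{for all }F\in\mathcal F.
\end{equation}
In particular, by \eqref{eq:F1}, all $x_i'$ and $y_i'$ lie in $\mathcal L(\Theta)$.

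Now consider the following linear forms over $K$ in the unknown $(\xi,\eta)\in K^n\times K^n$:
\begin{equation}\label{eq:linear}
\xi_ix_j'-\eta_iy_j'\quad(1\leq i,j\leq n),\qquad\beta(\xi,x')\quad(\beta\in\mathcal B_0),\qquad\beta(\eta,x')\quad(\beta\in\mathcal B_1).
\end{equation}
Their coefficients lie in $\mathcal L(\Theta)$. Their values at $(\xi,\eta)=(x^{(p)},y^{(p)})$ are the derivatives of \eqref{eq:F2}, \eqref{eq:F3} and \eqref{eq:F4}. By \eqref{eq:small}, these values lie in $\mathcal L(\Theta)$ as well.

We claim that the forms \eqref{eq:linear} have no common zero $(\xi,\eta)\neq(0,0)$. Such a zero would satisfy $\xi\otimes x'=\eta\otimes y'$. Since $x'$ and $y'$ are non-zero, the vectors $\xi$ and $\eta$ would then be non-zero and proportional. Consequently $\beta(\xi,x')=0$ for every $\beta$ in $\mathcal B_0$ and in $\mathcal B_1$. By Lemma \ref{lem:forms}, this gives $\xi_ix_j'=0$ for all $i$ and $j$, which is absurd.

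We can therefore choose $2n$ of the forms \eqref{eq:linear} whose determinant $\delta$ is non-zero. By Cramer's rule, the functions $\delta$, $\delta x_i^p$ and $\delta y_i^p$ all lie in $\mathcal L(2n\Theta)$. This means that $\divi(\delta)+2n\Theta$ is effective and bounds the poles of every $x_i^p$ and $y_i^p$. In other words,
\[
p\Delta\leq\divi(\delta)+2n\Theta.
\]
Taking degrees, we get $p\leq4n(p+1)/q$. Hence $q\leq6n$, contrary to our choice of $q$.
\end{proof}

\begin{proposition}\label{prop:transcendental}
If $t\in k$ is transcendental over $\FF_p$, then $V_t$ contains no rational curve.
\end{proposition}

\begin{proof}
Since $V_t$ is finite over $\Aff^{2n}_k$, a rational curve in $V_t$ gives vectors $x,y\in K^n$, not both constant, such that
\[
F(x,y)\in\wp(K)\quad(F\in\mathcal F),\qquad t\,(x_i^{p+1}-y_i^{p+1})\in\wp(K)\quad(1\leq i\leq n).
\]
If $x'=y'=0$, we replace $t$ and all coordinates of $x$ and $y$ by their $p$-th roots. The elements of $\mathcal F$ have coefficients in $\FF_p$, so Lemma \ref{lem:root} shows that these conditions are preserved, and $t$ remains transcendental. After finitely many steps, we have $(x',y')\neq(0,0)$.

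Choose $i$ with $(x_i',y_i')\neq(0,0)$. As $D_{ii}\in\mathcal F$, we can apply Proposition \ref{prop:lowgenus} to $x_i$ and $y_i$, with $s=t$. It shows that both functions are non-constant, and that the ratio of their inseparable degrees is $q^e$ for an integer $e$ with $t=t^{q^e}$. Since $t$ is transcendental, $e=0$. So $x_i'$ and $y_i'$ are both non-zero, which contradicts Lemma \ref{lem:cramer}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}]
Let $T$ be the complement of $\FF_q$ in $\Aff^1_{\Fpbar}$. The varieties $V_t$ are the geometric fibers of a smooth affine morphism $V\to T$. Let $Y$ be the closure of $V$ in a projective space over $T$. Then $Y$ is integral, and hence flat over $T$, and its generic fiber is geometrically integral. After shrinking $T$, all geometric fibers of $Y\to T$ are integral, so each of them contains the corresponding $V_t$ as a dense open subset.

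The closed fibers are unirational by Proposition \ref{prop:algebraic}. Proposition \ref{prop:transcendental}, applied over an algebraic closure of $\Fpbar(t)$, shows that the geometric generic fiber of $V\to T$ contains no rational curve. In particular, the geometric generic fiber of $Y\to T$ is not uniruled.
\end{proof}

\begin{remark}
The smooth projective family of Theorem \ref{thm:main} was obtained by resolving the geometric generic fiber. In the same way, a smooth projective model of $V_t$ over the algebraic closure of $\FF_p(t)$ would make the family of Theorem \ref{thm:all} smooth, after replacing $T$ by a curve which dominates it. We have not constructed such a model.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BT}
F.~Bogomolov and Yu.~Tschinkel.
Rational curves and points on K3 surfaces.
\emph{Amer. J. Math.}, 127:825--835, 2005.

\bibitem{Borel}
A.~Borel.
\emph{Linear algebraic groups}. Second edition, Graduate Texts in Mathematics 126. Springer, 1991.

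\bibitem{BM}
H.~Brenner and P.~Monsky.
Tight closure does not commute with localization.
\emph{Ann. of Math. (2)}, 171:571--588, 2010.

\bibitem{Church}
B.~Church.
Obstructions to unirationality for product-quotient surfaces over $\Fpbar$.
arXiv preprint, 2025.

\bibitem{Fujiki}
A.~Fujiki.
Deformation of uniruled manifolds.
\emph{Publ. Res. Inst. Math. Sci.}, 17:687--702, 1981.

\bibitem{GV}
G.~van der Geer and M.~van der Vlugt.
On the existence of supersingular curves of given genus.
\emph{J. Reine Angew. Math.}, 458:53--61, 1995.

\bibitem{SGA1}
A.~Grothendieck.
\emph{Rev\^etements \'etales et groupe fondamental (SGA 1)}. Lecture Notes in Mathematics 224. Springer, 1971.

\bibitem{HPT}
B.~Hassett, A.~Pirutka, and Yu.~Tschinkel.
Stable rationality of quadric surface bundles over surfaces.
\emph{Acta Math.}, 220:341--365, 2018.

\bibitem{Kollar}
J.~Koll\'ar.
\emph{Rational curves on algebraic varieties}. Ergebnisse der Mathematik und ihrer Grenzgebiete (3) 32. Springer, 1996.

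\bibitem{Levine}
M.~Levine.
Deformations of uni-ruled varieties.
\emph{Duke Math. J.}, 48:467--473, 1981.

\bibitem{Lipman}
J.~Lipman.
Desingularization of two-dimensional schemes.
\emph{Ann. of Math. (2)}, 107:151--207, 1978.

\bibitem{Mason}
R.~C. Mason.
\emph{Diophantine equations over function fields}. London Mathematical Society Lecture Note Series 96. Cambridge University Press, 1984.

\bibitem{Pheidas}
T.~Pheidas.
Hilbert's tenth problem for fields of rational functions over finite fields.
\emph{Invent. Math.}, 103:1--8, 1991.

\bibitem{Shioda74}
T.~Shioda.
An example of unirational surfaces in characteristic $p$.
\emph{Math. Ann.}, 211:233--236, 1974.

\bibitem{Shioda77}
T.~Shioda.
Some results on unirationality of algebraic surfaces.
\emph{Math. Ann.}, 230:153--168, 1977.

\end{thebibliography}
\end{document}
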